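\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\F{{\mathbb F}}\def\A{{\mathbb A}}\def\Gm{{\mathbb G}_{\rm m}}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\SO{{\rm SO}}
\def\Gal{{\rm Gal}}\def\Disc{{\rm Disc}}\def\ur{{\rm ur}}
\def\g{{\mathfrak g}}\def\h{{\mathfrak h}}\def\cc{{\mathfrak c}}
\def\git{/\!\!/}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Squarefree values of invariant polynomials:\\ symmetric pairs and infinite stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhargava determined the density of squarefree values of an invariant polynomial under hypotheses that include a finite generic stabilizer, an asymptotic count of integral orbits, and the existence of certain rational changes of variable. We give criteria that require no orbit count and that apply in cases where the other two hypotheses fail. We deduce that the Weyl discriminant of every reductive symmetric pair over $\Q$, and in particular of every reductive Lie algebra, takes squarefree values with the expected density. The same holds for the basic invariants of every coregular representation of a semisimple group with connected generic stabilizer.
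\end{abstract}

\section{Introduction}

Let $f\in\Z[x_1,\ldots,x_m]$ have no repeated factor over $\Q$, and let $c_p$ be its number of zeros in $(\Z/p^2\Z)^m$. It is conjectured that
\begin{equation}\label{dens}
\lim_{N\to\infty}\frac{\#\{v\in\Z^m\cap[-N,N]^m: f(v)\mbox{ squarefree}\}}{(2N+1)^m}=\prod_p(1-c_p/p^{2m}).
\end{equation}
Bhargava \cite[Theorem 2.1]{Bh} proved (\ref{dens}) for an invariant $f$ of a group $G$ acting on a vector space $V$, subject to six conditions. These ask that the generic stabilizer be finite and that the integral orbits have been counted. They also ask that, whenever $p^2\mid f(v)$, some element of $G(\Q)$ either lower the height of $v$ or move it into a small subvariety modulo $p$. The last condition fails already for binary quartic forms, which are treated in \cite{Bh} by a special embedding.

Our aim is to prove (\ref{dens}) for entire classes of representations lying outside these conditions. Throughout, $G$ is connected, and $G$ and $V$ are defined over $\Q$. We identify $V$ with affine $m$-space by an arbitrary basis.

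\subsection{Squarefree values of Weyl discriminants}

Let $\h$ be a reductive Lie algebra over $\Q$ with an involution $\theta$. Let $V$ be the $(-1)$-eigenspace of $\theta$, and let $G$ be the identity component of the fixed group of $\theta$ in the adjoint group. Choose a Cartan subspace $\cc\subset V_{\bar\Q}$, with root system $\Sigma$ and Weyl group $W$, so that $\bar\Q[V]^G=\bar\Q[\cc]^W$. The {\it Weyl discriminant} $\Delta\in\Q[V]$ is the invariant whose restriction to $\cc$ is the product of the roots $\alpha\in\Sigma$ with $\alpha/2\notin\Sigma$.

\begin{theorem}\label{sym}
For every pair $(\h,\theta)$, every nonzero rational multiple of $\Delta$ with integer coefficients satisfies $(\ref{dens})$.
\end{theorem}

There is no hypothesis on the type, the stabilizer, or the $\Q$-form. In particular, pairs over number fields are included by restriction of scalars. Binary quartic forms come from the pair $(\mathfrak{sl}_3,\mathfrak{so}_3)$. Other cases are:
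\begin{itemize}
\item[(i)] all adjoint representations (for $E_8$, this is a polynomial of degree $240$ in $248$ variables);
\item[(ii)] the discriminant of the characteristic polynomial of a general, symmetric, or Hermitian matrix;
\item[(iii)] $\det(XX^t)\,\Disc(\det(x-XX^t))$, where $X$ is an $n\times n'$ matrix with $n<n'$;
\item[(iv)] the discriminants, of degree $48$, of the representations $2\otimes14$, $2\otimes20$, $2\otimes32$, and $2\otimes56$ arising from $F_4$, $E_6$, $E_7$, and $E_8$.
\end{itemize}

The closest earlier results are those of Bhargava--Shankar--Wang \cite{BSW1,BSW2} and Oller \cite{Ol}, who treat discriminants as polynomials {\it in the invariants}. Such results do not directly pass to $V$. The number of lattice points with given invariants is governed by class groups and Selmer groups, whose mass might lie on a sparse set of invariants. On $V$ itself the necessary estimate was obtained for certain spaces of genus one models \cite{Bh,BH}. It is recorded as open in \cite{Laga} even for the split pairs of types $A$, $D$, $E$; see also \cite{BSW3}.

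\subsection{Squarefree values of basic invariants}

We call $V$ {\it coregular} if $\Q[V]^G$ is freely generated by homogeneous polynomials $f_1,\ldots,f_r$. We take these to have integer coefficients.

\begin{theorem}\label{coreg}
Let $V$ be a coregular representation of a semisimple group whose generic stabilizer has at most two connected components. Then each $f_i$, and also the product $f_1\cdots f_r$, satisfies $(\ref{dens})$.
\end{theorem}

The stabilizer may have any dimension and need not be reductive, and the orbits need not degenerate along $f_i=0$. Examples are the basic invariants of any semisimple Lie algebra, the octic invariant of a half-spin representation of ${\rm Spin}_{14}$, the determinant $\det(u,Xu,\ldots,X^{n-1}u)$, and the hyperdeterminant of format $2\times n\times(n+1)$. Theorem~\ref{crit2} treats further invariants, among them the hyperdeterminant of format $2\times n\times n$.

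\subsection{Squarefree values of nodal discriminants}

Let $G\subset\GL(V)$ be semisimple with finite generic stabilizer $A$. A point is {\it stable} if its orbit is closed and its stabilizer is finite. The {\it discriminant} of $V$ is a reduced integral equation for the codimension one part of the non-stable locus. We call a $G$-stable divisor {\it nodal} if, for a generic point $v$ of it, the closed orbit in $\overline{Gv}$ has one-dimensional stabilizer. We call $A$ {\it symplectic} if it is abelian and the commutator pairing $A\times A\to\mu_n$ is nondegenerate in some central extension of $G$ by $\mu_n$ over $\Q$. The trivial group is symplectic.

\begin{theorem}\label{nodal}
If $A$ is symplectic, and the discriminant is nodal and irreducible over $\Q$, then the discriminant satisfies $(\ref{dens})$.
\end{theorem}

Here $V$ need not be coregular. One would like to have the same conclusion for every discriminant, with no hypothesis on $A$ or on the degeneration. We do not prove this. Nor do we obtain a rate of convergence in (\ref{dens}).

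\subsection{Method of proof}

There are three ingredients. The first is a version of the geometric sieve of Ekedahl \cite{Ek} (see also \cite{Po,Bh}) for orbits, valid throughout the cusp of any semisimple group. The second is an upper bound for the number of lattice points in one geometric orbit. Up to a factor $N^\epsilon$, it involves the stabilizer only through its group of components. It comes from the unfolding argument of Siegel and Weil; compare \cite{BR}.

The third is a reciprocity argument that lets us make changes of variable over $\bar\Q$ instead of $\Q$. It is modelled on Hecke's theorem that the class of the different is a square \cite[Satz 176]{He}. It uses the quadratic maps of Zarhin and Poonen--Rains \cite{PR} and the twisted forms of \cite{BGW}. The plan of turning a condition modulo $p^2$ into a condition modulo $p$, if need be in another representation, is due to Bhargava \cite{Bh} and Bhargava--Shankar--Wang \cite{BSW1}.

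In Section 2 we state two general criteria and deduce Theorem~\ref{coreg}. The criteria are proved in Section 3. Theorems~\ref{nodal} and \ref{sym} are proved in Sections 4 and 5.

\section{Two criteria for squarefree values of invariant polynomials}

All varieties and groups are spread out over $\Z[1/S]$, where $S$ is a sufficiently large finite set of primes. {\it Generic} means outside a fixed proper closed subvariety. We call $v\in V(\Z_\ell)$ {\it balanced} if its stabilizer satisfies $G_v(\Q_\ell^\ur)\subset G(\Z_\ell^\ur)$.

Let $G\subset\GL(V)$ be semisimple, and let $f$ be an integral invariant with no repeated factor. Consider the following conditions.
\begin{enumerate}
\item The points with infinite stabilizer form a subvariety of codimension $\ge2$.
\item There are closed subvarieties $Y,Z\subset V$ of codimension $\ge2$, with $Y$ stable under $G$, having the following property. For each large prime $p$, each generic $v\in V(\Z_p)$ whose reduction is not in $Z$ has a {\it companion} $v^*\in V(\Z_p)\cap G(\bar\Q_p)v$, which reduces into $Y$ if $p^2\mid f(v)$.
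\item Either (a) the companions can always be taken in $G(\Q_p)v$, or (b) the generic stabilizer is symplectic and the companions can always be taken to be balanced.
\end{enumerate}

\begin{theorem}\label{crit1}
Under Conditions $1$--$3$, the polynomial $f$ satisfies $(\ref{dens})$.
\end{theorem}

Case (a) is the form of Bhargava's Condition 6 used for genus one models of degrees 3, 4, and 5. It now needs no fundamental domain, orbit count, or bound on preimages. Case (b) includes binary quartic forms. The second criterion allows infinite stabilizers.

\begin{theorem}\label{crit2}
Let $V$ be as in Theorem~$\ref{coreg}$, and put $d_i=\deg f_i$ and $d=\sum d_i$. Let $F\in\Z[y_1,\ldots,y_r]$ have no repeated factor. Suppose that, for some $\eta>0$,
\begin{equation}\label{down}
\#\{b\in\Z^r: |b_i|\le N^{d_i},\ p^2\mid F(b)\mbox{ for some prime }p>N^{1/4}\}=O(N^{d-\eta}).
\end{equation}
Then $F(f_1,\ldots,f_r)$ satisfies $(\ref{dens})$.
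\end{theorem}

For $F=y_i$ or $y_1\cdots y_r$, the left side of (\ref{down}) is $O(N^{d-1}+N^d\sum_{p>N^{1/4}}p^{-2})$. This proves Theorem~\ref{coreg}. For $\SL_n\times\SL_n$ acting on pairs $(X_1,X_2)$ of $n\times n$ matrices, the generic stabilizer is a torus and the $f_i$ are the coefficients of $\det(xX_1-yX_2)$. The discriminant of binary $n$-ic forms satisfies (\ref{down}) by the tail estimates of \cite{BSW2}. Hence (\ref{dens}) holds for the $2\times n\times n$ hyperdeterminant $\Disc(\det(xX_1-yX_2))$.

\section{A geometric sieve for orbits}

We use standard invariant theory as in \cite{PV}, and reduction theory and the finiteness of class numbers as in \cite{PlR}.

\subsection{Reduction to good points}

Since $c_p=O(p^{2m-2})$, only $O(N^m/M)$ lattice points of $[-N,N]^m$ have $p^2\mid f(v)$ for some $M<p\le\sqrt N$. So (\ref{dens}) follows from the Chinese remainder theorem, provided that only $o(N^m)$ points have $p^2\mid f(v)$ for some $p>\sqrt N$.

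Assume that $G$ is semisimple, or that $G$ is reductive and the generic fibres of $V\to V\git G$ are single orbits. Choose a $G$-stable dense open cone $V^\circ\subset V$ having a smooth geometric quotient. We may assume that over $V^\circ$ the stabilizers form a smooth group scheme with finite \'etale component group, and that the reductive quotients of their identity components form a reductive group scheme. After shrinking $V^\circ$, there are a homogeneous invariant $h$ and a closed subvariety $Z$ of codimension $\ge2$ with
\[V_h\setminus Z\subset V^\circ\subset V_h:=\{h\ne0\}.\]
We may replace $h$ by a multiple, and enlarge $Z$, whenever convenient. If $G$ is semisimple with finite generic stabilizer, then generic points are stable by Popov's criterion. In that case we take $V^\circ=V_h$, consisting of stable points.

Fix $S$, and compact sets $C_\ell\subset V^\circ(\Q_\ell)$ for $\ell\in S\cup\{\infty\}$. Call $v\in\Z^m\cap[-N,N]^m$ {\it good} if
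\begin{itemize}
\item[(i)] $v/N\in C_\infty$, and $v\in C_\ell$ for $\ell\in S$;
\item[(ii)] $v$ does not reduce into $Z$ modulo any $\ell\notin S$;
\item[(iii)] every $\Q$-character of $G_v^0$ has a positive power that extends to a $\Q$-character of $G$.
\end{itemize}

\begin{lemma}\label{good}
The upper density of the points that are not good can be made arbitrarily small by the choice of $S$ and the $C_\ell$.
\end{lemma}

\begin{proof}
Choose $S$ by Ekedahl's theorem \cite[Theorem 3.3]{Bh} to deal with (ii), and then the $C_\ell$ to deal with (i). The character groups of the $G_v^0$ form a local system on $V^\circ$ with finite monodromy. By Hilbert irreducibility, for $v$ in a set of density one, each $\Q$-character of $G_v^0$ comes from a global section $\chi$. This section is $G$-equivariant because $G$ is connected.

Let $O$ be the generic orbit, a homogeneous space over $\Q(V)^G$, and let $x$ be a point of $O$ over a finite extension. Then $\chi$ defines a line bundle on $G/G_x^0$. Its norm to $O$ is an equivariant line bundle, on which the identity components of the stabilizers act by a positive power of $\chi$. As $O$ is a limit of open subsets of $V$, the bundle is trivial. Its linearization is therefore a character of $G$, which gives (iii).
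\end{proof}

It thus suffices to prove, for each fixed choice of $S$ and the $C_\ell$, that
\begin{equation}\label{tail}
\#\{v\mbox{ good}: p^2\mid f(v)\mbox{ for some }p>\sqrt N\}=o(N^m).
\end{equation}
From now on, constants may depend on these choices and on $\epsilon$, and $N$ is large.

Let $S_v$ consist of $S$ and the primes dividing $h(v)$. Then $C^{|S_v|}\ll N^\epsilon$ for any constant $C$. Let $\Gamma_v$ be the Galois group of the maximal extension of $\Q$ unramified outside $S_v\cup\{\infty\}$. For a finite $\Gamma_v$-group $A$, put
\[\kappa_v(A)=\#H^1(\Gamma_v,A).\]
A {\it negligible} set is a union of $O(N^{1/8})$ proper closed $G$-stable subvarieties of $V_{\bar\Q}$ of bounded degree. It contains $O(N^{m-7/8})$ lattice points of $[-N,N]^m$.

\subsection{The number of orbits that meet a subvariety modulo a large prime}

We first need Ekedahl's sieve in a box with unequal sides.

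\begin{lemma}\label{ek}
Let $P\ge2$. Let $F_1,\ldots,F_t\in\Z[x_1,\ldots,x_n]$ be not all zero, with no common nonconstant factor, and with coefficients of absolute value at most $P$. Let $P\le L_i\le P^C$. Among the lattice points with $|x_i|\le L_i$, the proportion at which the $F_j$ have a common prime factor $p>P$ is $O(1/P)$. The constant depends only on $n$, $t$, $C$, and the degrees.
\end{lemma}

\begin{proof}
If $n=0$ there is no such prime. Otherwise write $x=(x',x_n)$. By elimination, the ideal of the $F_j$ contains a nonzero polynomial $R(x')$ of bounded degree with coefficients $P^{O(1)}$. The proportion of $x'$ with $R(x')=0$ is $O(1/P)$. By induction, so is the proportion at which the coefficients of the $F_j$, as polynomials in $x_n$, have a common prime factor $>P$. For any other $x'$, only $O(1)$ primes $p>P$ divide $R(x')$, and each leaves $O(1)$ residues for $x_n$ modulo $p$.
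\end{proof}

\begin{theorem}\label{sieve}
Let $G$ be semisimple, and let $Y\subset V$ be closed and $G$-stable of codimension $\ge2$. Fix a lattice $\Lambda\subset V(\Q)$, a compact set $\Omega\subset V(\R)$, and $0<\delta\le1/2$. There are $\eta>0$ and negligible sets $E_N$ such that only $O(N^{m-\eta})$ orbits $G(\Q)x$ of stable points $x\in V(\Q)\setminus E_N$ have all the following properties:
\begin{itemize}
\item $G(\R)x$ meets $N\Omega$, and $G(\Q_\ell)x$ meets $\Lambda\otimes\Z_\ell$ for every prime $\ell$;
\item for some $p>N^\delta$, the orbit $G(\Q_p)x$ contains a point of $\Lambda\otimes\Z_p$ that reduces into $Y$.
\end{itemize}
\end{theorem}

\begin{proof}
{\it Reduction to boxes.} Let $T$ be a maximal $\Q$-split torus of $G$, and choose positive roots. We use the finiteness of the class number and reduction theory. After a fixed enlargement of $\Lambda$ and $\Omega$, each orbit contains a point $x\in\Lambda\cap aN\Omega$ that reduces into $Y$ modulo $p$. Here $a\in T(\R)^0$ satisfies $\alpha(a)\gg1$ for all positive roots $\alpha$. Choose coordinates along weight vectors, of weights $\chi_i$, such that $\Lambda\subset\Z^m$.

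If $x_i\ne0$ then $\chi_i(a)\gg1/N$. Since $x$ is stable, the convex hull of these weights has $0$ in its interior, and so $\|\log a\|\ll\log N$. Up to bounded factors, there are therefore $O(N^\epsilon)$ choices of $a$. Fix one.

Put $\mu=\prod_{\alpha>0}\alpha(a)$, with roots counted by multiplicity. The positive unipotent subgroup contains $\gg\mu$ integral elements $\gamma$ with $a^{-1}\gamma a$ bounded: exponentiate the points of a suitable fixed lattice whose $\alpha$-coordinates are at most $\alpha(a)$. The points $\gamma x$ are distinct, since $G_x$ is finite. They lie in the box
\[|x_i|\le L_i:=CN\chi_i(a),\qquad \prod L_i\asymp N^m.\]
So it suffices to show that $O(\mu N^{m-\eta})$ lattice points of this box lie outside $E_N$ and reduce into $Y$ modulo some $p>N^\delta$.

{\it Slices.} Let $F_1,\ldots,F_t$ be integral equations for $Y$. Let $c$ be an integer exceeding $m$ and their degrees. Put $P_j=N^{\eta c^j}$, with $\eta$ chosen so that $P_{m+1}=N^{\delta/4}$. For some $0\le j\le m$, no $L_i$ lies in $(P_j,P_{j+1}]$. Write $P=P_j$ and $I=\{i:L_i\le P\}$. The box is covered by $O(P^m)$ slices $V_z=\{x:x_I=z\}$ with $z\in\Z^I$. Each contains $O(\mu N^m/Q)$ of its lattice points, where
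\[Q=\mu\prod_{i\in I}L_i.\]
If $Q\ge N^{\delta/2}$ we are done, because $P^m\le N^{\delta/4}$. Suppose that $Q<N^{\delta/2}$.

The map $G\times V_z\to V$ is smooth at $(g,x)$ exactly when the linear map $X\mapsto(Xx)_I$ on $\g={\rm Lie}\,G$ is surjective. Use a basis of $\g$ consisting of weight vectors $X_\beta$ that act by integer matrices. We call the $|I|\times|I|$ minors of this linear map simply {\it the minors}; if $I$ is empty, the only minor is $1$. In the box we have $(X_\beta x)_i\ll L_i/\beta(a)$. A product of factors $\beta(a)^{-1}$ over distinct basis vectors is $O(\mu)$. Hence every minor is $O(Q)$, and so is smaller than $N^\delta$ in absolute value.

Let $E_N$ be the union of the closures of the sets of critical values of the maps $G\times V_z\to V$, over all $I$ and all $z\in\Z^I$ with $|z_i|\le P_m$. By generic smoothness it is negligible. At a lattice point of the box outside $E_N$, some minor is nonzero. By the size bound, that minor is not divisible by $p$.

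{\it The sieve on a slice.} If $V_z\subset Y$ then $V_z\subset E_N$. Otherwise let $F_0$ be the primitive greatest common divisor of the polynomials $F_1,\ldots,F_t$ restricted to $V_z$. On the smooth locus of $G\times V_z\to V$, the inverse image $G\times(Y\cap V_z)$ of $Y$ has codimension $\ge2$. Hence all the minors vanish on $F_0=0$. By Gauss's lemma, each irreducible factor of $F_0$ divides each minor over $\Z$. Thus $p\nmid F_0(x)$ at the points being counted, and $p$ divides all the quotients $F_1/F_0,\ldots,F_t/F_0$ at $x$.

These quotients have no common factor, and their coefficients are $O(P^{c-1})$. The sides of the slice exceed $P^c$. Lemma~\ref{ek} shows that a proportion $O(P^{-c})$ of the slice is counted. If any point is counted, then a minor is nonzero, so $Q\gg1$. The total is therefore $O(P^{m-c}\mu N^m)=O(\mu N^{m-\eta})$.
\end{proof}

\subsection{The number of good points in a geometric orbit}

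Let $G$ be as in \S3.1, and let $s$ be the dimension of a generic orbit. Suppose given a homogeneous equivariant polynomial map $\nu:V\to\wedge^sV$ that spans $\wedge^s(\g v)$ for generic $v$ and vanishes only in codimension $\ge2$. Put $\rho=s-\deg\nu$. We add the zeros of $\nu$ to $Z$ and remove them from $V^\circ$.

\begin{proposition}\label{fibre}
Let $v$ be good.
\begin{itemize}
\item[\rm(a)] The orbit $G(\Q)v$ contains $O(N^{\rho+\epsilon})$ good points.
\item[\rm(b)] The good points of $G(\bar\Q)v$ lie in $O(N^\epsilon\kappa_v(\pi_0G_v))$ orbits of $G(\Q)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $M=G_v^0$. We use three bounds that depend only on the root datum of the reductive quotient of $M$. They are bounds for the Tamagawa number $\tau(M)$, for the sets $H^1(\Q_\ell,M)$, and for the fibres of $H^1(\Q,M)\to\prod_{\ell\le\infty}H^1(\Q_\ell,M)$. They follow from the formulas for these quantities in \cite{Sa,Ko,PlR}, since a root datum admits only finitely many finite group actions up to conjugacy.

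(a) Fix a compact neighbourhood $U=\prod U_\ell$ of $1$ in $G(\A)$, with $U_\ell=G(\Z_\ell)$ for primes $\ell\notin S$ and $UU^{-1}\cap G(\Q)=1$. To each good point $\gamma^{-1}v$ attach the set $\gamma U$. These sets embed disjointly in $M(\Q)\backslash G(\A)$. Their elements $g$ satisfy $|\chi(g)|\asymp1$ for $\chi$ in a basis of the $\Q$-characters of $G$. They also satisfy $g_\ell^{-1}v\in X_\ell$, where
\begin{itemize}
\item $X_\infty$ is $N$ times a fixed compact subset of $V^\circ(\R)$;
\item $X_\ell$ is a fixed compact subset of $V^\circ(\Q_\ell)$ for $\ell\in S$;
\item $X_\ell=\{x\in V(\Z_\ell):\nu(x)\not\equiv0\bmod\ell\}$ for $\ell\in S_v\setminus S$;
\item $X_\ell=V^\circ(\Z_\ell)$ for $\ell\notin S_v$.
\end{itemize}
We bound the volume of the set of all such $g$.

The form dual to $\nu$ is an invariant volume form on the orbit, so $M$ is unimodular. Pull this form back to the finite cover $M\backslash G$. On the part of the orbit where a given coordinate $\nu_J$ of $\nu$ is largest, the measure is $|dx_J|/|\nu_J|$, and the projection $x\mapsto x_J$ is \'etale of bounded degree. The inverse image of $X_\ell$ therefore has volume $O(N^\rho)$ at $\infty$, and volume $O(1)$ uniformly for $\ell\in S_v$. For $\ell\notin S_v$ it lies in $(M\backslash G)(\Z_\ell)$, which has volume $\ell^{-s}\#G(\F_\ell)/\#M(\F_\ell)$. Inserting the usual convergence factors for $G$ and $M$ makes the latter volume $1+O(\ell^{-2})$. So the image of our set in $M(\A)\backslash G(\A)$ has volume $O(N^{\rho+\epsilon})$.

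By (iii), each fibre of the projection to this image has volume $O(\tau(M)L^*)$. Here $L^*$ is the leading coefficient at $1$ of the Artin $L$-function of the character group of $M$. The splitting field has bounded degree and is unramified outside $S_v$, so its discriminant is $N^{O(1)}$. Artin induction and the Brauer--Siegel theorem give $L^*\ll N^\epsilon$. This proves (a).

(b) The transporter from $v$ to another good point of its geometric orbit is a $G_v$-torsor. It extends to a torsor over $\Z_\ell$ for every $\ell\notin S_v$. Its scheme of components thus has at most $\kappa_v(\pi_0G_v)$ possible classes. Fix a class, and replace $v$ by a good point having that class. The transporter to any other such point now has a component defined over $\Q$. That component is an $M$-torsor, and by Lang's theorem it is trivial at every prime $\ell\notin S_v$. There are $O(C^{|S_v|})$ such torsors, and each determines the rational orbit.
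\end{proof}

\subsection{Twisting}

Now let $G\subset\GL(V)$ be semisimple with finite abelian generic stabilizer. Let $v\in V^\circ(\Q)$. A point $gv\in V(\Q_\ell)$, with $g\in G(\bar\Q_\ell)$, has a {\it class} $[g^{-1}\sigma(g)]\in H^1(\Q_\ell,G_v)$. Conjugation by $g$ identifies its stabilizer with $G_v$. A class is {\it unramified} if it becomes trivial over $\Q_\ell^\ur$. Lang's theorem gives the following fact for $\ell\notin S$.
\begin{itemize}
\item[$(*)$] Let $x\in V(\Z_\ell)$. Every cocycle of $\Gal(\Q_\ell^\ur/\Q_\ell)$ with values in $G_x\cap G(\Z_\ell^\ur)$ represents the class, relative to $x$, of a point of $V(\Z_\ell)\cap G(\Z_\ell^\ur)x$.
\end{itemize}

\begin{lemma}\label{hecke}
Suppose that the generic stabilizer is symplectic. For each $\ell\notin S$, let $v_\ell$ be a balanced point in the geometric orbit of $v$, with class $\zeta_\ell$. Assume that $v_\ell=v$ for almost all $\ell$. Then there is $\xi\in H^1(\Q,G_v)$ such that $\xi_\ell-\zeta_\ell$ is unramified for all $\ell\notin S$. In particular, $\xi_\ell$ is the class of a point of $V(\Z_\ell)\cap G(\Z_\ell^\ur)v_\ell$.
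\end{lemma}

\begin{proof}
The commutator pairing identifies $A=G_v$ with its Cartier dual. Over $\Q$ and each of its completions, let $q$ be the composite $H^1(A)\to H^1(G)\to H^2(\mu_n)$. It satisfies
\[q(x+y)-q(x)-q(y)=\pm\, x\cup y\]
with a fixed sign; see \cite{PR}. It vanishes on the class of any point, since that class is trivial in $H^1(G)$. By $(*)$, therefore, $q(\zeta_\ell+y)=0$ for every unramified $y$. Hence
\begin{equation}\label{qq}
\zeta_\ell\cup y=\mp\, q(y)\qquad\mbox{for all unramified }y\in H^1(\Q_\ell,A).
\end{equation}

For $\ell\nmid n$, the unramified classes form their own annihilator. By Poitou--Tate duality \cite{Mi}, the class $\xi$ exists provided that
\[\sum_{\ell\notin S}{\rm inv}_\ell(\zeta_\ell\cup y_\ell)=0\]
for every $y\in H^1(\Q,A)$ that is unramified outside $S$ and trivial at $S\cup\{\infty\}$. By (\ref{qq}), this sum is, up to sign, the sum of all the local invariants of $q(y)\in{\rm Br}(\Q)$. It is therefore zero.
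\end{proof}

Let $Y$ and $\delta$ be as in Theorem~\ref{sieve}, and take $h$ to vanish on $Y$. Let $v\in V(\Z[1/S])$ lie in $G(\R)\cdot NC_\infty$, and in $C_\ell$ for each $\ell\in S$. We call $v$ {\it special} if there are $\xi\in H^1(\Q,G_v)$ and a prime $p>N^\delta$ with the following property: for every $\ell\notin S$, $\xi_\ell$ is the class of a point of $V(\Z_\ell)$, and for $\ell=p$ this point reduces into $Y$.

\begin{proposition}\label{twist}
There are $\eta>0$ and negligible sets $E_N$ such that $\sum\kappa_v(G_v)=O(N^{m-\eta})$. The sum is over any set of special points outside $E_N$ that lie in distinct geometric orbits.
\end{proposition}

\begin{proof}
Let $v$ be special. Then $p\in S_v$. For $\ell\notin S_v$, the classes of points of $V(\Z_\ell)$ are exactly the unramified classes. So we may add to $\xi$ any element of $H^1(\Gamma_v,G_v)$ that is trivial at $S_v$. This gives $\gg N^{-\epsilon}\kappa_v(G_v)$ classes with the same property as $\xi$.

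Their images $\tau\in H^1(\Q,G)$ are trivial outside $S\cup\{\infty\}$, and so lie in a fixed finite set \cite{BS}. Fix a cocycle for each $\tau$, and let $(G_\tau,V_\tau)$ be the twisted representation. It is identified with $(G,V)$ over $\bar\Q$. The classes in $H^1(\Q,G_v)$ above $\tau$ correspond bijectively to the $G_\tau(\Q)$-orbits in $V_\tau(\Q)\cap G(\bar\Q)v$, compatibly with localization \cite{BGW}. It remains to check that the orbits obtained are among those counted by Theorem~\ref{sieve} for $(G_\tau,V_\tau)$.

For $\ell\notin S$, trivialize $\tau$ over $\Q_\ell$, integrally for almost all $\ell$. The images of the $V(\Z_\ell)$ are the completions of a lattice in $V_\tau(\Q)$. Our orbits have the required properties at these primes.

Let $\ell\in S\cup\{\infty\}$. We claim that the twisted orbits of the points $x\in C_\ell$ all meet one compact subset of $V_\tau(\Q_\ell)$. A single finite Galois extension $K/\Q_\ell$ splits $\tau$, all the groups $G_x$, and all their cocycles. The finitely many cocycles $\Gal(K/\Q_\ell)\to G_x(K)$ vary continuously with $x$, locally on $C_\ell$. The orbit maps of $G(K)$ on the space of $G(K)$-valued cocycles are open, by the implicit function theorem and the vanishing of $H^1(K/\Q_\ell,\g_K)$. By compactness, those of our cocycles that are cohomologous to $\tau$ are carried to $\tau$ by elements of a fixed compact subset of $G(K)$. This proves the claim, and supplies both $\Omega$ and the lattice at the primes of $S$.
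\end{proof}

\subsection{Proofs of Theorems \ref{crit1} and \ref{crit2}}

For Theorem~\ref{crit1}, take $\nu(v)=X_1v\wedge\cdots\wedge X_sv$, where the $X_i$ form a basis of $\g$. By Condition 1 it vanishes only in codimension $\ge2$, and $\rho=0$. Let $v$ be good, with $p^2\mid f(v)$ and $p>\sqrt N$.

In case (a), the orbit $G(\Q)v$ has the properties in Theorem~\ref{sieve}, and Proposition~\ref{fibre}(a) gives (\ref{tail}). In case (b), apply Lemma~\ref{hecke} with $v_\ell=v^*$ for $\ell\in S_v\setminus S$ and $v_\ell=v$ otherwise. It shows that $v$ is special. Propositions~\ref{fibre} and \ref{twist} then give (\ref{tail}).

For Theorem~\ref{crit2}, let $\pi=(f_1,\ldots,f_r)$. As $G$ is semisimple, $\Q(V)^G=\Q(f_1,\ldots,f_r)$, so we may assume that $\pi$ separates the orbits in $V^\circ$. Let $\nu$ be the contraction of $df_1\wedge\cdots\wedge df_r$ with a generator of $\wedge^mV$. Then $\rho=m-d$.

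We check that $\nu$ vanishes on no divisor. An irreducible such divisor would be $G$-stable, and so would have a reduced equation $P\circ\pi$. Since $\pi$ maps it onto $\{P=0\}$, the image of $d\pi$ at its generic point contains the tangent space of $\{P=0\}$. Also $d(P\circ\pi)\ne0$ there. Thus $d\pi$ is surjective, a contradiction. In particular, $F\circ\pi$ has no repeated factor.

Since $\pi_0G_v$ has order at most two, $\kappa_v(\pi_0G_v)\le2^{|S_v|+1}$. By Proposition~\ref{fibre}, each fibre of $\pi$ contains $O(N^{m-d+\epsilon})$ good points. Now (\ref{down}), applied with a constant multiple of $N$, gives (\ref{tail}). \qed

\section{The density of squarefree values of nodal discriminants}

Let $G\subset\GL(V)$ be semisimple with finite generic stabilizer $A$, and let $Y$ be the locus of points with infinite stabilizer. Let $D=\{\Delta=0\}$ be a nodal divisor, with $\Delta$ irreducible over $\Q$. There may be other non-stable divisors.

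\subsection{A normal form along the divisor}

\begin{lemma}\label{normal}
A generic point of $D$ has finite stabilizer. There are an integer $k\ge1$ and a $G$-stable dense open set $D^\circ\subset D$ with the following property. For large $\ell$, every $v\in V(\Z_\ell)$ that reduces into $D^\circ$ can be written as
\[v=w+e_++\Delta(v)e_-,\]
where $w,e_+,e_-\in V(\Z_\ell)$ have weights $0,k,-k$ under a closed embedding $\lambda:\Gm\to G$ over $\Z_\ell$. Moreover, some finite \'etale subgroup $\mathcal A\subset G$ over $\Z_\ell$, of order $|A|$, normalizes $\lambda(\Gm)$ and fixes $w$ and $e_++e_-$.
\end{lemma}

\begin{proof}
Let $R$ be the henselization of the local ring of $V$ at the generic point of $D$. It contains a copy of its residue field $K$. Let $v\in V(R)$ be the tautological point, with reduction $\bar v$. By \cite{Ke}, the closed orbit in $\overline{G\bar v}$ has a $K$-point $w_0$. Let $H$ be its stabilizer.

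Luna's theorem \cite{Lu} gives an $H$-stable complement $\mathcal N$ to $\g w_0$ and a saturated neighbourhood $\mathcal S$ of $w_0$ in $w_0+\mathcal N$, such that $G\times^H\mathcal S\to V$ is strongly \'etale. This map is an isomorphism on the fibres of the quotient maps through $w_0$, so $\bar v$ lifts to a $K$-point. Replacing the slice by the fibre of $G\times^H\mathcal S\to G/H$ through that point, we may assume that $\bar v\in\mathcal S(K)$.

The group $H^0$ is a one-dimensional torus. If $r=\dim V\git G$, then $\dim\mathcal N=r+1$. Also $\dim\mathcal N^H=r-1$, this being the dimension of the Luna stratum of $w_0$. On the complementary $H$-stable plane, $H^0$ acts nontrivially and with determinant one. It thus has weights $\pm k$ with $k\ge1$. In weight coordinates $x,y$, the non-stable locus of $\mathcal S$ is $xy=0$. After shrinking $\mathcal S$, it follows that $\Delta|_{\mathcal S}$ is a unit times $xy$. Since $D$ is smooth at $\bar v$, exactly one of $x(\bar v),y(\bar v)$ is nonzero. So $\bar v$ has finite stabilizer, the weight lines are defined over $K$, and $H^0\cong\Gm$.

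By Hensel's lemma, $v=gu$ with $g\in G(R)$ and $u\in\mathcal S(R)$ lifting $\bar v$. We can write $u=w+e_++\Delta(v)e_-$, where $H$ fixes $w$ and $e_\pm$ generate the weight lines over $R$. Let $\mathcal A$ be the stabilizer of $e_++e_-$ in $H_R$. \'Etale locally, this vector is $H^0$-conjugate to a unit multiple of a constant vector. So $\mathcal A$ is finite \'etale, and its order is that of the stabilizer of a generic point of $\mathcal S$, namely $|A|$. Translating by $g$ gives the required data over $R$.

These data are defined over an \'etale neighbourhood $U\to V$ that has a section over a dense open set $D^\circ\subset D$. Spread them out. A point of $V(\Z_\ell)$ reducing into $D^\circ$ lifts to $U(\Z_\ell)$, and so inherits the data. Finally, we may replace $D^\circ$ by $GD^\circ$. Indeed, for large $\ell$, the Lang--Weil estimate shows that every $\F_\ell$-point of $GD^\circ$ has a $G(\F_\ell)$-translate in $D^\circ$.
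\end{proof}

\begin{lemma}\label{comp}
In Lemma~$\ref{normal}$, let $v$ be generic, and put $j={\rm ord}_\ell\Delta(v)$ and $i=\lfloor j/2\rfloor$.
\begin{itemize}
\item[\rm(a)] The point $v^*=\lambda(\ell^{i/k})v$ lies in $V(\Z_\ell)$, and it reduces into $Y$ if $j\ge2$.
\item[\rm(b)] If $k=1$ then $v^*\in G(\Q_\ell)v$. If $k\ge2$ then $v^*$ is balanced.
\item[\rm(c)] The elements of $G_v(\bar\Q_\ell)$ that commute with $\lambda$ are integral.
\end{itemize}
\end{lemma}

\begin{proof}
We have $v^*=w+\ell^ie_++\ell^{-i}\Delta(v)e_-$. If $j\ge2$, its reduction is that of $w$, which is fixed by $\lambda$. This proves (a), and the case $k=1$ of (b) is clear.

The point $u=w+\sqrt{\Delta(v)}\,(e_++e_-)$ lies in $\lambda(\bar\Q_\ell^\times)v$. Its stabilizer has order $|A|$, and so equals $\mathcal A(\bar\Z_\ell)$. The stabilizer of $\lambda(t)u$ therefore consists of the elements $a\in\mathcal A$ that commute with $\lambda$, together with the elements $\lambda(t^2)a$ for which $a\in\mathcal A$ inverts $\lambda$. This proves (c).

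For $v^*=\lambda(t)u$, the valuation of $t$ is $0$ if $j$ is even and $-1/(2k)$ if $j$ is odd. In the first case the whole stabilizer is integral. In the second case, the elementary divisors of $\lambda(t^2)a$ have valuations $-n/k$, where $n$ runs over the weights of $\lambda$ on $V$. These weights have greatest common divisor one. If $k\ge2$, the valuations are not all integers, so $\lambda(t^2)a\notin G(\Q_\ell^\ur)$. Thus $v^*$ is balanced.
\end{proof}

\subsection{Proof of Theorem \ref{nodal}}

Condition 1 holds by Lemma~\ref{normal}. Let $Z$ be the closure of the complement of $D^\circ$ in the non-stable locus. The stabilizer scheme is finite over the stable locus, so a point with stable reduction is balanced and may serve as its own companion. For points reducing into $D^\circ$, use Lemma~\ref{comp}. This gives Condition 2, with 3(a) if $k=1$ and 3(b) if $k\ge2$. Theorem~\ref{crit1} applies. \qed

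\section{The density of squarefree values of Weyl discriminants}

We now prove Theorem~\ref{sym}. Proposition~\ref{fibre} reduces the problem to a weighted count of invariants. We then bound that count in an auxiliary representation with finite stabilizers, chosen separately for each root length.

\subsection{Reduction to the space of invariants}

Let $\pi:V\to B=V\git G$. By Kostant--Rallis \cite{KR}, $B$ is an affine space, $\pi$ is flat and is smooth outside codimension two, and the fibres over $\Delta\ne0$ are single orbits. So $\Delta$ has no repeated factor. Moreover, Proposition~\ref{fibre} applies with $\rho=m-d$, as in \S3.5, where $d$ is the sum of the degrees of the basic invariants.

The estimate for primes $p>\sqrt N$ required in \S3.1 does not depend on the lattice. By Ekedahl's sieve, it may be proved for each irreducible factor of $\Delta\in\Q[B]$ separately. We may therefore assume that the pair is the restriction of scalars of an absolutely irreducible pair over a number field $E$. Let $\Sigma$ now denote the irreducible root system of the latter. We describe our constructions over $E$. Restriction of scalars to $\Q$ is understood, so that polynomials are replaced by their norms and Galois modules by induced modules.

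We have $B=\cc/W$, where the Galois group acts on $\cc$ by permuting the simple roots. A point $b\in B(E)$ with $\Delta(b)\ne0$ determines a Galois action on $\Z\Sigma$. Write $L_b$ for the resulting module $\Z\Sigma/2\Z\Sigma$. In types $A_n$, $D_{2n+1}$, and $E_6$, the diagram automorphism equals $-1$ modulo $W$. Scaling $\cc$ by a square root then identifies $B$ with its split form, without changing $L_b$. So we may assume that the permutation action is trivial, except in type $D_{2n}$.

Let $v$ be good, with $\pi(v)=b$. The centralizer of $v$ in $V$ is the Lie algebra of a torus $T_v$ in the adjoint group, with character group $\Z\Sigma$. The stabilizer of $v$ in the full fixed group of $\theta$ is $G_v^0\cdot T_v[2]$; see \cite{KR}. Thus $\pi_0G_v$ is a subquotient of the dual of $L_b$.

For Galois modules of bounded order, the following hold up to factors $O(N^\epsilon)$.
\begin{itemize}
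\item $\kappa_v$ is unchanged by Cartier duality. This follows from Poitou--Tate duality and the global Euler characteristic formula \cite{Mi}.
\item $\kappa_v$ does not increase on passing to a submodule. By duality, the same holds for quotients.
\item $\kappa_v$ is submultiplicative in extensions, and is bounded on any module independent of $v$.
\end{itemize}
Hence the fibre of $\pi$ over $b$ contains $O(N^{m-d+\epsilon}\kappa_v(L_b))$ good points. Let $F$ be the factor of $\Delta$ belonging to one $W$-orbit of roots. It suffices to prove that
\begin{equation}\label{goal}
\sum_b\kappa_v(L_b)=O(N^{d-\eta}),
\end{equation}
where $b$ runs over the images of the good points $v$ for which $p^2\mid F(b)$ with some $p>\sqrt N$. We may omit from the sum $O(N^{1/4})$ proper subvarieties of $B$ of bounded degree.

\subsection{The auxiliary representations}

Let $\Phi$ be an irreducible reduced root system, not of type $C_n$ for any $n\ge1$. (This excludes $A_1$ and $B_2$.) Let $(G_\Phi,V_\Phi)$ be the pair attached to the involution $\rho^\vee(-1)\vartheta$ of the split adjoint group of type $\Phi$. Here $\rho^\vee$ is half the sum of the positive coroots, and $\vartheta$ is the pinned automorphism given by $-w_0$. In type $D_{2n}$ we also allow twists by pinned automorphisms. We use the following facts from \cite{KR}; see also \cite{Th}.

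The group $G_\Phi$ is semisimple, acts faithfully, and is split in the untwisted case. A Cartan subspace is a Cartan subalgebra. The stable points are the regular semisimple ones, and their stabilizers lie in the $2$-torsion of their centralizing tori. The degrees of the basic invariants add up to $\dim V_\Phi$. Finally, there is a Kostant section $b\mapsto v_b$, transverse to the orbits. The cocharacter $\rho^\vee$ shows that this section commutes with scaling up to the action of $G_\Phi$.

At a generic point of the wall of a root $\alpha$, the centralizer has derived algebra $\mathfrak{sl}_2$, and it provides a Luna slice. So each non-stable divisor is nodal, and $\lambda$ in Lemma~\ref{normal} parametrizes the image of $\SO_2\subset\SL_{2,\alpha}$. It follows that:
\begin{itemize}
\item if $\alpha^\vee(-1)=1$ in the adjoint group then $k=1$, and otherwise $k=2$ and $\lambda(-1)=\alpha^\vee(-1)$;
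\item an element $x$ of the stabilizer commutes with $\lambda$ if $\alpha(x)=1$, and inverts it if $\alpha(x)=-1$.
\end{itemize}
These identities hold at the generic point used in Lemma~\ref{normal}. They therefore hold for its $\ell$-adic specializations, where $\pm\alpha$ are the roots that vanish on $v$ modulo $\ell$.

\begin{lemma}\label{sympl}
In types $A_n$ $(n\ge2)$, $D_n$, $E_n$, and $G_2$, every divisor has $k=2$, and the generic stabilizer is symplectic. It is the quotient of $\Z\Phi^\vee/2\Z\Phi^\vee$ by the $2$-torsion $Z_2$ of the centre of the simply connected group.
\end{lemma}

\begin{proof}
In these types $\alpha^\vee(-1)$ is never central, so $k=2$. Let $K$ be the fixed group of the involution in the simply connected group. It is connected, $G_\Phi=K/Z_2$, and the generic stabilizer in $K$ is $\Z\Phi^\vee/2\Z\Phi^\vee$. The fundamental group of $K$ has order two, and its generator $z$ is given by $\SO_2\subset\SL_{2,\alpha}$ for any long root $\alpha$; see \cite{AB}.

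It follows that, for $\alpha$ long, lifts of $\alpha^\vee(-1)$ and of an element $x$ of the stabilizer have commutator $z$ exactly when $\alpha(x)=-1$. The long roots span a sublattice of odd index in $\Z\Phi$. So the radical of the commutator pairing is $Z_2$.

It remains to find a rational character of the kernel of the universal cover of $G_\Phi$ that is nontrivial on $z$. In the split case, all characters of this kernel are rational. In twisted type $D_{2n}$, the characters nontrivial on $z$ form a torsor under the dual of $Z_2$. This is the module $\F_2^2$ for a subgroup of $\GL_2(\F_2)$. It is projective, so the torsor has a fixed point. Pushing out gives the required central extension. After restriction of scalars, we push out once more by the norm.
\end{proof}

Suppose now that the quotient of $V_\Phi$ is identified with $B$. Since $\pi$ is flat and the Kostant section is transverse, a $G_\Phi$-stable subvariety of codimension $\ge2$ pulls back under $v\mapsto v_{\pi(v)}$ to one of codimension $\ge2$. Enlarge $Z$ and $S$, and use the same $h$ for both representations. Then, for good $v$ and $\ell\notin S$, the point $v_b$ is $\ell$-integral, and its reduction is either stable or in exactly one of the sets $D^\circ$. It also satisfies the compactness conditions of \S3.4. Negligible sets in $V_\Phi$ give sets that may be omitted from (\ref{goal}). By Proposition~\ref{twist}, therefore, (\ref{goal}) follows once we show, for the points $b$ in that sum, that
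\begin{equation}\label{need}
\kappa_v(L_b)\ll N^\epsilon\kappa_v\bigl((G_\Phi)_{v_b}\bigr)\qquad\mbox{and}\qquad v_b\mbox{ is special}.
\end{equation}

\subsection{Proof of Theorem \ref{sym}}

{\it Types $A_n$ $(n\ge2)$, $D_n$, $E_n$, and $G_2$.} Take $\Phi=\Sigma$. The module $\Z\Phi^\vee/2\Z\Phi^\vee$ is $L_b$ in the simply laced types, and is its dual in type $G_2$. Since $Z_2$ does not depend on $b$, the first part of (\ref{need}) holds. Lemmas~\ref{sympl} and \ref{comp} give balanced companions at all $\ell\notin S$, and the companion at $p$ reduces into $Y$. By Lemma~\ref{hecke}, $v_b$ is special.

\medskip
{\it Types $B_n$, $C_n$, and $BC_n$ $(n\ge1)$.} Here $B$ is the space of monic polynomials $g(x)=\prod(x-t_i^2)$ of degree $n$, and $F$ is $g(0)$ or $\Disc(g)$. Let $J$ be the sum-zero submodule of the permutation module $\F_2^n$, taken modulo $(1,\ldots,1)$ when $n$ is even. Then $L_b$ has a filtration with one quotient $J$ and all other quotients trivial.

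If $n\le2$ then $J=0$, so $\kappa_v(L_b)\ll N^\epsilon$. Also, over $E$, the polynomial $F$ is one of a system of basic invariants, say of degree $e$. After enlarging $Z$, the condition in (\ref{goal}) says that this coordinate of $b$ is a nonzero element of $\mathfrak p^2$, for a prime $\mathfrak p$ of $E$ of norm $p>\sqrt N$. There are $O(N^{e[E:\Q]}/p^2)$ such elements with all conjugates $O(N^e)$. Summing over $\mathfrak p$ gives (\ref{goal}).

Let $n\ge3$. For $F=g(0)$, take $\Phi=B_n$, so that $G_\Phi=\SO_n\times\SO_{n+1}$. The generic stabilizer is the sum-zero submodule of $\F_2^n$, which has $J$ as a quotient. The divisor $F=0$ belongs to the short roots, so $k=1$. By Lemma~\ref{comp}, $v_b$ is special with $\xi=0$.

For $F=\Disc(g)$, use $V_{A_{n-1}}\oplus\A^1$, where the trivial summand records the trace of $g$. Its generic stabilizer is $J$, and $v_b$ is special by the argument for type $A$. The roots of $g$ have size $O(N^2)$, so we apply Proposition~\ref{twist} with $N^2$ in place of $N$ and with $\delta=1/4$. The dimension of the representation is $n(n+1)/2=d/2$, and (\ref{goal}) follows.

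\medskip
{\it Type $F_4$.} Take $\Phi=\Sigma$ or its dual root system, whichever makes $F$ belong to the {\it short} roots of $\Phi$. A rational $W$-invariant inner product identifies the two quotients with $B$. The stabilizer $A=\Z\Phi^\vee/2\Z\Phi^\vee$ of $v_b$ is the dual of $L_b$ in the first case, and is $L_b$ in the second. So the first part of (\ref{need}) holds.

Let $A'\subset A$ be spanned by the coroots of the short roots. These coroots span a lattice $D_4$, and $\Z\Phi^\vee$ is its dual $D_4^*$. Thus $A'=D_4/2D_4^*$ has order four, and every long root is trivial on $A'$. Let $W'$ be the subgroup generated by the long reflections. Then $W/W'\cong S_3$ acts faithfully on $A'$.

The basic invariants of $W'$ have degrees $2,4,4,6$. They can be chosen so that $S_3$ acts on the span of the two quartics by its reflection representation and fixes the other two. Hence $B=\A^2\times B'$, where $B'$ is the quotient of $V_{A_2}$, and $F$ is a constant multiple of the discriminant on $B'$. Let $u\in V_{A_2}$ be the Kostant point over the image of $b$. Its stabilizer is isomorphic to $A'$ as a Galois module.

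Let $\ell\notin S$ divide $F(b)$, and put $j={\rm ord}_\ell F(b)$. For both $u$ and $v_b$ we have $k=2$. For both, $\lambda(-1)$ is the nonzero element of $A'$ fixed by the reflection in the wall on which $b$ lies modulo $\ell$. So the companions of $u$ and $v_b$ in Lemma~\ref{comp} come from the same class $\zeta_\ell\in H^1(\Q_\ell,A')$. It is the image of $\ell^{\lfloor j/2\rfloor}\in H^1(\Q_\ell,\mu_2)$ under $\lambda$. Put $\zeta_\ell=0$ for the other primes $\ell\notin S$. Lemma~\ref{hecke}, applied to $u$, gives $\xi\in H^1(\Q,A')$ such that $\xi_\ell-\zeta_\ell$ is unramified for all $\ell\notin S$.

We claim that the image of $\xi$ in $H^1(\Q,A)$ makes $v_b$ special. There are three kinds of primes $\ell\notin S$.
\begin{itemize}
\item If $\ell\mid F(b)$, apply $(*)$ to the balanced companion of $v_b$. For $\ell=p$ the resulting point reduces into $Y$.
\item If $v_b$ has stable reduction, apply $(*)$ to $v_b$ itself.
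\item Otherwise $v_b$ reduces into the divisor of the long roots. These roots are trivial on $A'$, so $A'$ commutes with $\lambda$ and is integral by Lemma~\ref{comp}(c). Again $(*)$ applies to $v_b$.
\end{itemize}
This proves (\ref{need}) in type $F_4$, and completes the proof of Theorem~\ref{sym}. \qed

\end{document}
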